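# Lifted partial smoothing for fully nonlinear HJB equations with memory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider stochastic control problems with memory (path-dependent, delay and Volterra equations) in which the control enters the diffusion coefficient. Their HJB equations are fully nonlinear, infinite dimensional and highly degenerate. We prove that the value function is the unique classical solution, with Hölder continuous second derivatives in the directions of the noise. The diffusion is uniformly elliptic, the kernel may have jumps and a singularity of order $r^{H-1/2}$, and the data are Lipschitz in the present state and in the $L^p$ norm of the past, with $H+1/p>1$. The result fails when $H+1/p=1$. The proof lifts the problem to the space of free trajectories, following Gozzi and Masiero, and replaces their Gaussian smoothing with a bootstrap based on the Evans–Krylov theorem. A verification theorem and optimal feedback controls follow.

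**Key words:** Fully nonlinear HJB equations in infinite dimension; path-dependent PDEs; stochastic Volterra and delay equations; partial smoothing; controlled diffusion coefficient.

**AMS classification:** 93E20, 35R15, 35B65, 49L20, 60H20.

## 1 Introduction

We study the finite horizon optimal control of
$$X_s=\theta(s)+\int_t^sK(s-r)\,dM_r,\qquad dM_r=b(r,X,a_r)\,dr+\sigma(r,X,a_r)\,dW_r, \tag{1.1}$$
where $a$ is the control and the coefficients depend on the past of $X$. The choice $K=I$ gives path-dependent SDEs, jumps of $K$ give pointwise delays, and $K(r)=r^{H-1/2}$ gives rough volatility models. Since the control acts on $\sigma$, an optimal feedback must be a function of the *second* derivative of the value function. Without memory, this derivative exists by the theorem of Evans and Krylov [Ev, Kr]. With memory, the existence of classical solutions has, to our knowledge, been open, even for $K=I$ and smooth data.

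We settle this question for uniformly elliptic $\sigma$ and Lipschitz data (Theorem 3.3), and show that our condition on the memory is sharp (Proposition 3.5). We then obtain a verification theorem and optimal feedbacks (Theorem 5.2).

The starting idea is due to Gozzi and Masiero [GM]. They regard the value function as a function of the whole free trajectory $\{Pe^{tA}x\}_{t>0}$ of the observed variables, and prove smoothing only in the directions of the control. Their equation is semilinear with additive noise, so the Cameron–Martin formula provides the smoothing. No Gaussian measure is available here, and we use the lift differently.

In a time $h$ the lifted state moves by about $\sqrt h$ along $K(\cdot-t)$. The rest of its displacement is a curve of height $h^H$, essentially carried by intervals of length $h$. Its $L^p$ norm is $h^{H+1/p}=o(h)$. A value function that is Lipschitz for this norm is therefore within $o(h)$ of a solution of a finite dimensional Bellman equation.

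The obstacle is that, when $\sigma$ depends on the state, the usual estimates give Lipschitz continuity only in $L^2$. This is insufficient for rough kernels and for pointwise delays. We overcome it by showing that regularity along $K$ improves the dependence on the trajectory, and conversely. Finitely many rounds bring the exponent past the second order.

The earlier work falls into three groups.

First, path derivatives were introduced in [Du, CF], and extended to Volterra processes in [VZ], whose state variable we use. Path-dependent PDEs were proposed in [Pe]. Classical solutions are known for semilinear equations with smooth data [PW, WYZ] and for certain linear equations with Hölder data [BT]. Fully nonlinear equations have been treated by viscosity solutions [ETZ, RTZ], and their first vertical derivative is studied in [BLT].

Second, for equations in Hilbert spaces, Lions [Li] obtained $C^{1,1}$ bounds in the nondegenerate directions for bounded evolutions. For delay equations, $C^{1,\alpha}$ regularity in the present variable is proved in [RS, FFS] by treating the past as a parameter. These are the closest results to ours. They lead to optimal feedbacks when the diffusion is not controlled [FS].

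Third, second order BSDEs were first formulated with a process representing the second derivative [CSTV]. The general existence theory [STZ] replaces it with a nondecreasing process. For $G$-martingales it is recovered in [PSZ], on a completion of the cylindrical functionals. Proposition 5.1 provides it under explicit conditions on the data.

Our iteration over scales is the perturbation method of Caffarelli and Safonov [Ca, Sa], in the parabolic form of [Wa]. Describing path derivatives through pathwise Taylor expansions is in the spirit of [BMZ].

Section 2 contains the partial smoothing estimates. Section 3 gives the main result on the HJB equation, and Section 4 gives three examples. Section 5 treats verification and feedbacks. Appendix A fixes notation and states the two finite dimensional results we use.

## 2 Partial smoothing for the lifted value function

This section has four parts:

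- Subsection 2.1 describes the lift.
- Subsection 2.2 introduces the control problem.
- Subsection 2.3 shows that smoothing along $K$ improves the dependence on the trajectory.
- Subsection 2.4 proves the converse gain.

### 2.1 The lift and the spaces of paths

Suppose that $dY=AY\,ds+B\,dM$, $Y_t=y$, and that the data depend on $Y$ only through $X=PY$. Then $X$ has the form (1.1), with $K(r)=Pe^{rA}B$ and $\theta(s)=Pe^{(s-t)A}y$. This $\theta$ is the lift of $y$ used in [GM]. We take $\theta$ itself as the state, so that only $K$ needs assumptions.

**Hypothesis 2.1.** We have $K=K_0+\sum_iJ_i\mathbf 1_{(T_i,\infty)}$, with finitely many (possibly no) delays $T_i>0$ and matrices $J_i\in\mathbb R^{n\times d}$. Moreover $K_0\in C^1((0,\infty);\mathbb R^{n\times d})$ and, for some $H\in(0,1/2)$,
$$|K_0(r)|+r|K_0'(r)|\le Cr^{H-1/2},\qquad r>0 .$$

Only the values on $(0,T]$ matter. Thus $K=I$ is admissible, with any $H<1/2$.

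Fix $\delta\in(0,H)$, and set $\gamma=\frac12-H+\delta$ and $\mathcal X=C^\delta([0,T];\mathbb R^n)$. For $m\in C^\gamma(\mathbb R;\mathbb R^d)$ vanishing on $(-\infty,0]$, and $s\in[0,T]$, define
$$\mathcal K_0m(s)=\int_0^\infty K_0'(r)(m_{s-r}-m_s)\,dr,\qquad \mathcal Km(s)=\mathcal K_0m(s)+\sum_iJ_im_{s-T_i}.$$
Integration by parts gives $\mathcal Km(s)=\int_0^sK(s-r)\,dm_r$ when $m$ is Lipschitz. The same holds almost surely when $m$ is an Itô process with bounded coefficients.

**Definition 2.2.** For $t\in[0,T)$ and $h\in(0,T]$, let $\mathcal M(t,h)$ be the set of $m\in C^\gamma(\mathbb R;\mathbb R^d)$ that vanish on $(-\infty,t]$ and are constant on $[t+h,\infty)$. Put
$$\bar m=m_{t+h},\qquad |m|_h=h^{\gamma-1/2}[m]_\gamma,\qquad e^{t,h}_s=\min\{(s-t)^+/h,\,1\}.$$
We call $m$ a *bridge* if $\bar m=0$.

All increments of $m$ are bounded by $\sqrt h\,|m|_h$, and $|e^{t,h}\xi|_h=|\xi|/\sqrt h$ for $\xi\in\mathbb R^d$. If $[t',t'+h']\subset[t,t+h]$, then $\mathcal M(t',h')\subset\mathcal M(t,h)$ and $|m|_h\le|m|_{h'}$.

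**Lemma 2.3.** Let $m\in\mathcal M(t,h)$. Then $\mathcal K_0m$ and $\mathcal Km$ vanish on $[0,t]$, and for $s\ge t$
$$\|\mathcal K_0m\|_{\mathcal X}+\|\mathcal Km\|_{\mathcal X}\le C[m]_\gamma\le C|m|_h, \tag{2.1}$$
$$|\mathcal Km(s)|\le C\sqrt h\,(h+s-t)^{H-1/2}|m|_h\le Ch^H|m|_h. \tag{2.2}$$
If $m$ is a bridge, then also
$$|\mathcal K_0m(s)|\le Ch^{3/2}(h+s-t)^{H-3/2}|m|_h. \tag{2.3}$$

*Proof.* The jump terms satisfy (2.1) and (2.2) directly. For $\mathcal K_0$ we have
$$|\mathcal K_0m(s)-\mathcal K_0m(s')|\le C[m]_\gamma\int_0^\infty r^{H-3/2}\min\{r,|s-s'|\}^\gamma dr\le C[m]_\gamma|s-s'|^\delta .$$
This proves (2.1). Since $[m]_\gamma h^\delta=h^H|m|_h$, it also proves (2.2) and (2.3) for $s\le t+2h$.

For $s>t+2h$, the difference $m_{s-r}-m_s$ is bounded by $\sqrt h|m|_h$ and vanishes for $r\le s-t-h$. For a bridge it also vanishes for $r\ge s-t$. Integrating $r^{H-3/2}$ over the remaining range gives both bounds. ∎

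### 2.2 The control problem

**Hypothesis 2.4.**

(i) $U$ is a compact metric space. The maps $b,\sigma,\ell$ are bounded and continuous on $[0,T]\times C([0,T];\mathbb R^n)\times U$, with values in $\mathbb R^d$, $\mathbb R^{d\times d}$ and $\mathbb R$. Moreover $\sigma\sigma^\top\ge c_0I$ with $c_0>0$.

(ii) There is $p\ge1$ with $H+1/p>1$ such that $\phi\in\{b,\sigma,\ell\}$ and the final cost $g$ satisfy
$$|\phi(t,x,a)-\phi(t,y,a)|\le C\big(|x(t)-y(t)|+\|x-y\|_{L^p(0,t)}\big),$$
$$|g(x)-g(y)|\le C\big(|x(T)-y(T)|+\|x-y\|_{L^p(0,T)}\big).$$

(iii) For $x\in\mathcal X$, we have $|\phi(t,x,a)-\phi(s,x,a)|\le C(1+\|x\|_{\mathcal X})|t-s|^\delta$.

Hypotheses 2.1 and 2.4 are in force from now on. Note that $p<2$.

Let $W$ be the canonical $d$-dimensional Brownian motion. Let $\mathcal U_t$ be the set of $U$-valued processes that are progressive for the augmented filtration of the increments of $W$ after $t$. For continuous $\theta$ and $a\in\mathcal U_t$, the state equation is
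$$M_s=\int_t^sb(r,X,a_r)\,dr+\int_t^s\sigma(r,X,a_r)\,dW_r,\qquad X=\theta+\mathcal KM, \tag{2.4}$$
with $M=0$ before $t$. The *lifted state* is $\Theta_s=\theta+\mathcal K(M_{\cdot\wedge s})$, which coincides with $X$ on $[0,s]$. The cost and the value function are
$$J(t,\theta;a)=\mathbb E\Big[\int_t^T\ell(r,X,a_r)\,dr+g(X)\Big],\qquad u(t,\theta)=\inf_{a\in\mathcal U_t}J(t,\theta;a).$$

**Lemma 2.5.**

(i) Let $M$ be an Itô process with paths in $\mathcal M(t,h)$. Suppose that, for some large $k$, its coefficients are at all times bounded by $\varepsilon$ in $L^k(\Omega)$. Then $\||M|_h\|_k\le C_k\varepsilon$.

(ii) Equation (2.4) has a unique solution. If $X,X'$ correspond to $\theta,\theta+\rho$ and the same control, then $\|\phi(s,X',a_s)-\phi(s,X,a_s)\|_k\le C_k\|\rho\|_\infty$. Moreover,
$$|u(t,\theta+\rho)-u(t,\theta)|\le C\Big(\|\rho\|_{L^p(0,t)}+|\rho(T)|+\Big[\int_t^T(T-r)^{2H-1}|\rho(r)|^2dr\Big]^{1/2}\Big). \tag{2.5}$$

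(iii) For $t\le s\le T$,
$$u(t,\theta)=\inf_{a\in\mathcal U_t}\mathbb E\Big[\int_t^s\ell(r,X,a_r)\,dr+u(s,\Theta_s)\Big]. \tag{2.6}$$

(iv) We have
$$|u(t,\theta)-u(s,\theta')|\le C\big(|t-s|^H+\|\theta-\theta'\|_\infty\big). \tag{2.7}$$

*Proof.* (i) This follows from the Burkholder inequality, Kolmogorov's criterion and scaling.

(ii) Put $\Delta(s)=\big\||X'_s-X_s|+\|X'-X\|_{L^p(0,s)}\big\|_k^2$. Since $p<2$, the Burkholder and Minkowski inequalities give
$$\Delta(s)\le C\big(|\rho(s)|^2+\|\rho\|^2_{L^p(0,t)}\big)+C\int_t^s(s-r)^{2H-1}\Delta(r)\,dr .$$
By the singular Gronwall lemma, the same inequality holds with $|\rho(r)|^2$ in place of $\Delta(r)$ in the integral. This yields the first bound, and (2.5) for $J$ uniformly in $a$, hence for $u$. The same computation proves uniqueness and the convergence of Picard's iteration.

(iii) After time $s$, the process $X$ solves (2.4) with initial data $(s,\Theta_s)$. Freezing the Brownian path on $[t,s]$ turns $a$ into an element of $\mathcal U_s$, which gives "$\ge$". For "$\le$", partition $C([0,T];\mathbb R^n)$ into countably many Borel sets of diameter at most $\varepsilon$. By (ii), each set has a single $C\varepsilon$-optimal control in $\mathcal U_s$. Use it after time $s$ on the event that $\Theta_s$ lies in that set.

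(iv) Combine (2.5), (2.6), (2.2) and (i). ∎

### 2.3 From smoothing to dependence on the trajectory

The delays can carry the lack of smoothness of $g$ back to earlier times. We therefore define
$$\mathcal T=\Big\{T-\sum_in_iT_i:\ n_i\in\mathbb N_0\Big\}\cap[0,T],\qquad \tau(t)=\min\{t'-t:\ t'\in\mathcal T,\ t'>t\}$$
for $t<T$. The set $\mathcal T$ is finite, and equals $\{T\}$ if there are no delays. If $t+T_i<T$, then $\tau(t+T_i)\ge\tau(t)$. For $\theta\in\mathcal X$ put
$$w(t,\theta)=1+\|\theta\|_{\mathcal X}+1/\tau(t).$$

Consider an estimate with base point $(t,\theta)$ that involves paths $m,m'\in\mathcal M(t,h)$. We write $A\lesssim B$ for
$$A\le C\big(w(t,\theta)+|m|_h+|m'|_h\big)^qB,$$
where $C$ and $q$ depend only on the data and on the exponents in the statement. Three facts will be used repeatedly.

- If $h\ge\tau(t)/8$, then $1/h\lesssim1$.
- If $0\le s-t\le\tau(t)/2$, then $w(s,\theta+\mathcal Km)\le C(w(t,\theta)+|m|_h)$, by (2.1).
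- For the random paths below, $|m|_h$ has bounded moments of all orders, by Lemma 2.5(i). Hence expectations can be taken using Hölder's inequality.

**Definition 2.6.** Let $\mu\in[1/2,1)$. Property $(S_\mu)$ holds if there is $Z:[0,T)\times\mathcal X\to\mathbb R^d$ with $|Z|\lesssim1$ such that, for all $m,m'\in\mathcal M(t,h)$ and $s\in[t,t+h]\cap[0,T]$,
$$\big|u(s,\theta+\mathcal Km')-u(s,\theta+\mathcal Km)-Z(t,\theta)\cdot(\bar m'-\bar m)\big|\lesssim h^\mu|m'-m|_h .$$

**Lemma 2.7.** Property $(S_{1/2})$ holds with $Z=0$.

*Proof.* By (2.2), the curve $\rho=\mathcal K(m'-m)$ satisfies $|\rho(r)|\le C\sqrt h\,(r-t)^{H-1/2}|m'-m|_h$ for $r>t$, and it vanishes before $t$. Inserting this in (2.5), at time $s$, gives the bound $C(T-t)^{-1/2}\sqrt h\,|m'-m|_h$. ∎

In the rest of this section we assume $(S_\mu)$ and set
$$\lambda=\min\{\mu,1/p\},\qquad \nu=\min\{\mu+\delta,\,H+1/p\}.$$
Then $\mu<\nu\le\lambda+H$.

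**Lemma 2.8.** Let $t_1<T$, $\theta\in\mathcal X$, and let $\rho$ be continuous and vanish outside $[t_1,t_1+h]$. Then, for every $t\in[0,T]$,
$$|u(t,\theta+\rho)-u(t,\theta)|\le Cw(t_1,\theta)^q\,h^\lambda\|\rho\|_\infty .$$

*Proof.* If $h\ge\tau(t_1)/8$, use (2.7). Otherwise $t_2:=t_1+h<T$. For $t\ge t_2$, estimate (2.5) gives the bound $Ch^{1/p}\|\rho\|_\infty$.

Let $t\in[t_1,t_2]$. Fix a control, and let $M,M'$ be the solutions starting from $\theta,\theta+\rho$, stopped at $t_2$. They belong to $\mathcal M(t_1,h)$, and Lemma 2.5 gives
$$\||M'-M|_h\|_k\le C_k\|\rho\|_\infty,\qquad |\mathbb E(\bar M'-\bar M)|\le Ch\|\rho\|_\infty .$$
The expected running costs on $[t,t_2]$ differ by at most $Ch\|\rho\|_\infty$. By the case $t=t_2$,
$$|u(t_2,\theta+\rho+\mathcal KM')-u(t_2,\theta+\mathcal KM')|\le Ch^{1/p}\|\rho\|_\infty .$$
By $(S_\mu)$ at the deterministic base point $(t_1,\theta)$,
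$$\big|\mathbb E[u(t_2,\theta+\mathcal KM')-u(t_2,\theta+\mathcal KM)]\big|\lesssim(h+h^\mu)\|\rho\|_\infty .$$
These bounds are uniform in the control, so (2.6) gives the claim.

Finally let $t<t_1$. The two systems have the same $M$ up to time $t_1$, where their lifted states differ by $\rho$. Apply (2.6) and the case $t=t_1$. ∎

The next estimate says that the value function depends on a short path almost only through its endpoint.

**Lemma 2.9.** If $m\in\mathcal M(t,h)$ is a bridge, then for every $s\in[0,T]$
$$|u(s,\theta+\mathcal Km)-u(s,\theta)|\lesssim h^\nu|m|_h .$$

*Proof.* Write $\tau=\tau(t)$. If $h\ge\tau/8$, use (2.7) and (2.2). Otherwise we add $\mathcal Km$ to $\theta$ in pieces.

Let $\rho=\mathcal K_0m$ and $j_0=\lfloor\tau/(2h)\rfloor$. Let $\chi_j$ be the hat function with peak $1$ at $t+jh$ and support of length $2h$. For $0\le j\le j_0$, the curve $\chi_j\rho$ is supported in an interval of length $2h$ that starts in $[t,t+\tau/2]$. By (2.3),
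$$\|\chi_j\rho\|_\infty\le Ch^H(1+j)^{H-3/2}|m|_h .$$
The partial sums $(\chi_0+\dots+\chi_j)\rho$ have $\mathcal X$-norm at most $C(\|\rho\|_{\mathcal X}+h^{-\delta}\|\rho\|_\infty)\le C|m|_h$. Apply Lemma 2.8 to each piece. Since $\sum_j(1+j)^{H-3/2}<\infty$, the total change of $u$ is $\lesssim h^{\lambda+H}|m|_h$.

The remaining part of $\rho$ vanishes before $t+\tau/4$. By (2.3) its supremum is $\lesssim h^{3/2}|m|_h$, and (2.7) applies.

Lastly, $J_im_{\cdot-T_i}$ is supported in $[t+T_i,t+T_i+h]$ and is bounded by $C\sqrt h|m|_h$. It vanishes on $[0,T]$ unless $t+T_i<T$, in which case $\tau(t+T_i)\ge\tau$. By Lemma 2.8 it changes $u$ by $\lesssim h^{\lambda+1/2}|m|_h$. ∎

### 2.4 Improving the smoothing

The current value Hamiltonian and its minimum are
$$\mathcal H(t,\theta,z,\Gamma;a)=\tfrac12\operatorname{tr}\big(\sigma\sigma^\top(t,\theta,a)\Gamma\big)+b(t,\theta,a)\cdot z+\ell(t,\theta,a),\qquad F=\min_{a\in U}\mathcal H .$$

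Fix a base point $(t,\theta)$. Put $Z_0=Z(t,\theta)$, $F_0(\Gamma)=F(t,\theta,Z_0,\Gamma)$, and $\phi_0(a)=\phi(t,\theta,a)$ for $\phi\in\{b,\sigma,\ell\}$. For $h\le h_0:=\tau(t)/8$ define
$$v_h(s,\xi)=u(s,\theta+\mathcal Ke^{t,h}\xi),\qquad Q_h=[t,t+h]\times\{|\xi|\le\sqrt h\}.$$

**Lemma 2.10.** There is a continuous viscosity solution $\psi_h$ of $\partial_s\psi+F_0(D_\xi^2\psi)=0$ in $Q_h$ such that $\sup_{Q_h}|v_h-\psi_h|\lesssim h^\nu$.

*Proof.* For $a\in\mathcal U_s$, let $N_r=\int_s^r\sigma_0(a_{r'})\,dW_{r'}$, set to zero before $s$ and stopped at $t+h$. Define
$$\psi_h(s,\xi)=\inf_{a\in\mathcal U_s}\mathbb E\Big[\int_s^{t+h}(\ell_0+b_0\cdot Z_0)(a_r)\,dr+v_h(t+h,\xi+\bar N)\Big].$$
The function $v_h(t+h,\cdot)$ is Lipschitz, so $\psi_h$ solves the equation by Theorem A.2.

Let $(s,\xi)\in Q_h$, and write $e=e^{t,h}$. By (2.6),
$$v_h(s,\xi)=\inf_{a\in\mathcal U_s}\mathbb E\Big[\int_s^{t+h}\ell(r,X,a_r)\,dr+u\big(t+h,\theta+\mathcal K(e\xi+M)\big)\Big],$$
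where $M\in\mathcal M(t,h)$ is the solution starting from $(s,\theta+\mathcal Ke\xi)$, stopped at $t+h$.

Fix $a$. By Hypothesis 2.4 and (2.2),
$$\|\phi(r,X,a_r)-\phi_0(a_r)\|_k\lesssim h^\delta,\qquad r\in[s,t+h].$$
The expected running costs therefore differ by $\lesssim h^{1+\delta}$ when $\ell$ is replaced with $\ell_0$. The drift contributes at most $C\sqrt h$ to $|M-N|_h$, so also
$$\||M-N|_h\|_k\lesssim h^\delta,\qquad \Big|\mathbb E(\bar M-\bar N)-\mathbb E\int_s^{t+h}b_0(a_r)\,dr\Big|\lesssim h^{1+\delta}.$$
Property $(S_\mu)$ now gives
$$\Big|\mathbb E\Big[u\big(t+h,\theta+\mathcal K(e\xi+M)\big)-u\big(t+h,\theta+\mathcal K(e\xi+N)\big)-\int_s^{t+h}b_0(a_r)\cdot Z_0\,dr\Big]\Big|\lesssim h^{\mu+\delta}.$$
Since $N-e\bar N$ is a bridge, Lemma 2.9 gives
$$\mathbb E\big|u\big(t+h,\theta+\mathcal K(e\xi+N)\big)-v_h(t+h,\xi+\bar N)\big|\lesssim h^\nu .$$
All bounds are uniform in $a$, and we take the infimum. ∎

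Let $\bar\alpha$ and $C_1$ be the constants of Theorem A.1. They do not depend on the base point.

**Proposition 2.11.** Let $1/2<\beta\le\nu$, with $\beta\ne1$ and $\beta<1+\bar\alpha$. There are $Z'(t,\theta)\in\mathbb R^d$ and, if $\beta>1$, $\Gamma(t,\theta)\in\mathbb S^d$, both of size $\lesssim1$, such that for all $m\in\mathcal M(t,h)$ and $s\in[t,t+h]\cap[0,T]$
$$\big|u(s,\theta+\mathcal Km)-u(t,\theta)-Z'\cdot\bar m-R\big|\lesssim h^\beta . \tag{2.8}$$
Here $R=0$ if $\beta<1$, and $R=\frac12\Gamma\bar m\cdot\bar m-F_0(\Gamma)(s-t)$ if $\beta>1$. If $\mu>1/2$, then $Z'=Z$.

*Proof.* **Step 1: decay.** Let $\mathcal P$ be the set of polynomials
$$P(s,\xi)=c+z\cdot\xi+\tfrac12\Gamma\xi\cdot\xi-F_0(\Gamma)(s-t),$$
and put $\omega(h)=\inf_{P\in\mathcal P}\sup_{Q_h}|v_h-P|$. For $P\in\mathcal P$ with Hessian $\Gamma$, the function $\psi_h-P$ solves the equation of Theorem A.1 with $G=F_0(\cdot+\Gamma)-F_0(\Gamma)$. Adding to $P$ the polynomial given by that theorem yields another element of $\mathcal P$.

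For $\kappa\le1/4$ and $|\xi|\le\sqrt{\kappa h}$, the path $(e^{t,\kappa h}-e^{t,h})\xi$ is a bridge with $|\cdot|_h\le2$. Hence $|v_{\kappa h}-v_h|\lesssim h^\nu$ on $Q_{\kappa h}$. Together with Lemma 2.10, this gives
$$\omega(\kappa h)\le C_1\kappa^{1+\bar\alpha}\omega(h)+Cw(t,\theta)^qh^\nu .$$
Fix $\kappa$ with $C_1\kappa^{1+\bar\alpha}\le\kappa^\beta/2$, and put $h_j=\kappa^jh_0$. By (2.7), $\omega(h_0)\lesssim1\lesssim h_0^\beta$. Induction gives $\omega(h_j)\lesssim h_j^\beta$, uniformly in $j$.

**Step 2: the coefficients.** Choose $P_j\in\mathcal P$, with coefficients $c_j,z_j,\Gamma_j$, such that $|v_{h_j}-P_j|\lesssim h_j^\beta$ on $Q_{h_j}$. The coefficients of $P_0$ are $\lesssim1$, and $|P_{j+1}-P_j|\lesssim h_j^\beta$ on $Q_{h_{j+1}}$. Therefore
$$|c_j-u(t,\theta)|\lesssim h_j^\beta,\qquad |z_{j+1}-z_j|\lesssim h_j^{\beta-1/2},\qquad |\Gamma_{j+1}-\Gamma_j|\lesssim h_j^{\beta-1}.$$
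So $z_j\to Z'$, with $|z_j-Z'|\lesssim h_j^{\beta-1/2}$. If $\beta<1$, then $|\Gamma_j|\lesssim h_j^{\beta-1}$. If $\beta>1$, then $\Gamma_j\to\Gamma$, with $|\Gamma_j-\Gamma|\lesssim h_j^{\beta-1}$. Since $F_0$ is Lipschitz and $|F_0(0)|\lesssim1$, estimate (2.8) follows for $h=h_j$, $m=e^{t,h_j}\xi$ and $|\xi|\le\sqrt{h_j}$.

**Step 3: general paths.** Let $h'=\max\{h,|\bar m|^2\}$, so that $h'\lesssim h$. If $h'>h_0$, then $1\lesssim h$ and (2.8) is immediate. Otherwise choose $j$ with $h_{j+1}<h'\le h_j$. Apply Step 2 to $e^{t,h_j}\bar m$, and Lemma 2.9 to the bridge $m-e^{t,h_j}\bar m$.

Finally, let $\mu>1/2$. Compare (2.8) with $(S_\mu)$, for $s=t$ and the paths $\sqrt h\,e^{t,h}\xi$ and $0$. Dividing by $\sqrt h$ and letting $h\to0$ gives $Z'=Z$. ∎

**Proposition 2.12.** Property $(S_\mu)$ implies $(S_\beta)$ whenever $1/2<\beta\le\nu$ and $\beta<1$.

*Proof.* We use the function $Z'$ of Proposition 2.11. Take $m,m',s$ as in Definition 2.6, and put $\varepsilon=|m'-m|_h$ and $\zeta=\bar m'-\bar m$. If $h\ge\tau(t)/8$, use (2.7) and (2.2). If $\varepsilon\ge1$, use (2.8) twice. So assume $h<\tau(t)/8$ and $0<\varepsilon<1$. Let $\theta_1=\theta+\mathcal Km$, and note that $|\zeta|\le\varepsilon\sqrt h$.

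For $|\xi|\le1$, consider the difference
$$u(s,\theta_1+\sqrt h\,\mathcal Ke^{s,h}\xi)-u(s,\theta_1).$$
Expand it by (2.8) at $(s,\theta_1)$ with scale $h$, and also at $(t,\theta)$ with scale $2h$. Comparing the two expansions gives
$$|Z'(s,\theta_1)-Z'(t,\theta)|\lesssim h^{\beta-1/2}. \tag{2.9}$$

Now put $k_i=2^i\varepsilon^2h$ for $0\le i\le I$, where $h/2<k_I\le h$. Let $m^i=e^{s,k_i}\zeta$, so that $|m^i|_{k_i}\le1$. By (2.8) at $(s,\theta_1)$ with scale $k_0$,
$$|u(s,\theta_1+\mathcal Km^0)-u(s,\theta_1)-Z'(s,\theta_1)\cdot\zeta|\lesssim(\varepsilon^2h)^\beta\le\varepsilon h^\beta .$$
Each $m^i-m^{i-1}$ is a bridge in $\mathcal M(s,k_i)$ of norm at most $3|\zeta|/\sqrt{k_i}$. By Lemma 2.9, replacing $m^0$ with $m^I$ changes $u$ by
$$\lesssim|\zeta|\sum_ik_i^{\nu-1/2}\lesssim\varepsilon h^\nu .$$
Lastly, $m'-m-m^I$ is a bridge in $\mathcal M(t,2h)$ of norm at most $3\varepsilon$. So replacing $m^I$ with $m'-m$ changes $u$ by $\lesssim\varepsilon h^\nu$. These three estimates and (2.9) give $(S_\beta)$. ∎

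## 3 The HJB equation and its solution

The HJB equation of the problem is
$$\partial_tv+F\big(t,\theta,\nabla^Kv,\nabla^{2,K}v\big)=0\quad\text{on }[0,T)\times\mathcal X,\qquad v(T,\cdot)=g. \tag{3.1}$$
The derivatives are taken along $K(\cdot-t)$, which need not belong to $\mathcal X$. We therefore define them through a Taylor expansion.

**Definition 3.1.** A function $v:[0,T]\times\mathcal X\to\mathbb R$ is a *classical solution* if the following hold.

1. It satisfies (2.7).
2. There are $\alpha\in(0,1)$ and functions $\partial_tv$, $\nabla^Kv$, $\nabla^{2,K}v$ on $[0,T)\times\mathcal X$, with values in $\mathbb R,\mathbb R^d,\mathbb S^d$ and of size $\lesssim1$, such that for all $m\in\mathcal M(t,h)$ and $s\in[t,t+h]\cap[0,T]$
$$\Big|v(s,\theta+\mathcal Km)-v-(s-t)\partial_tv-\nabla^Kv\cdot\bar m-\tfrac12\nabla^{2,K}v\,\bar m\cdot\bar m\Big|\lesssim h^{1+\alpha}. \tag{3.2}$$
Here $v$ and its derivatives are evaluated at $(t,\theta)$ unless indicated otherwise.
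3. Equation (3.1) holds at every point.

**Lemma 3.2.** The derivatives in (3.2) are uniquely determined. For $\mathcal D\in\{\nabla^Kv,\nabla^{2,K}v\}$ and $0\le s-t\le\tau(t)/2$,
$$|\mathcal D(s,\theta')-\mathcal D(t,\theta)|\le C\big(w(t,\theta)+\|\theta'\|_{\mathcal X}\big)^q\big(s-t+\|\theta-\theta'\|_\infty\big)^{\alpha/2}. \tag{3.3}$$

*Proof.* Taking $m=0$ identifies $\partial_tv$. Now take $s=t$ and $m=\pm\sqrt h\,e^{t,h}\xi$, with $|\xi|\le1$. Up to errors $\lesssim h^\alpha$, the numbers $\nabla^Kv\cdot\xi$ and $\nabla^{2,K}v\,\xi\cdot\xi$ equal the centred first and second difference quotients of $v$. This proves uniqueness.

By (2.7), these quotients are Lipschitz in $\theta$ with constant $C/h$. The choice $h=\min\{T,\|\theta-\theta'\|_\infty^{1/2}\}$ gives (3.3) for $s=t$. For $\theta'=\theta$, take $h=s-t$ and evaluate the quotients at $(s,\theta)$ by (3.2) at $(t,\theta)$ with scale $2h$. The time terms cancel, leaving an error $\lesssim h^\alpha$. ∎

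**Theorem 3.3.** Let Hypotheses 2.1 and 2.4 hold. Then the value function $u$ is the unique classical solution of (3.1). In particular, $\nabla^Ku$ and $\nabla^{2,K}u$ exist at every point of $[0,T)\times\mathcal X$ and satisfy (3.3).

*Proof.* Choose $1/2=\mu_0<\mu_1<\dots<\mu_L<1$ with $\mu_{j+1}\le\mu_j+\delta$ and $\mu_L>1-\delta$. Since $H+1/p>1$, Lemma 2.7 and $L$ applications of Proposition 2.12 give $(S_{\mu_L})$. The corresponding exponent $\nu=\min\{\mu_L+\delta,H+1/p\}$ exceeds $1$.

Choose $\alpha\in(0,\bar\alpha)$ with $1+\alpha\le\nu$, and apply Proposition 2.11 with $\beta=1+\alpha$. We obtain (3.2) with
$$\nabla^Ku=Z,\qquad\nabla^{2,K}u=\Gamma,\qquad\partial_tu=-F(t,\theta,Z,\Gamma).$$
The last identity is the equation (3.1). The final condition is clear, and (2.7) has been proved. Uniqueness is Theorem 5.2(i), whose proof uses only Definition 3.1 and Lemma 3.2. ∎

**Remark 3.4.** For $K=I$ these are the Taylor coefficients for Dupire's horizontal and vertical perturbations. Indeed, (2.5) extends $u(t,\cdot)$ to the path $\theta+\xi\mathbf 1_{[t,T]}$. Replacing the jump with $e^{t,h}\xi$, where $h=|\xi|^{2+\varepsilon}$, changes $u$ by $O(|\xi|\sqrt h)=o(|\xi|^2)$. The remainder in (3.2) is then $O(|\xi|^{(2+\varepsilon)(1+\alpha)-q\varepsilon/2})$, which is $o(|\xi|^2)$ for small $\varepsilon$.

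The condition $H+1/p>1$ cannot be weakened, even for linear equations.

**Proposition 3.5.** Let $H\in(0,1/2]$ and $1/p=1-H$. Take $n=d=T=1$, $K(r)=r^{H-1/2}$, $b=\ell=0$ and $\sigma=1$. There is a final cost $g$, Lipschitz in $L^p(0,1)$, for which $u$ has no expansion (3.2) at $(0,0)$.

*Proof.* Let $I_j=[2^{-j},2^{1-j}]$, and put
$$L_jx=2^{jH}\int_{I_j}x(r)\,dr,\qquad g(x)=\sum_{j\ge1}j^{-1}|L_jx| .$$
Hölder's inequality gives $|L_jx|\le\|x\|_{L^p(I_j)}$. Hence $g$ is Lipschitz in $L^p$, with constant $(\sum_j j^{-1/H})^H$.

By scaling, $L_j\mathcal KW$ is a centred Gaussian variable with standard deviation $c_12^{-j}$, where $c_1>0$. The function $\Phi_j(y)=\mathbb E|L_j\mathcal KW+y|$ is therefore smooth, even and convex, with $\Phi_j''(0)=c_22^j$. Also $y_{j,h}:=L_j\mathcal Ke^{0,h}\to L_jK=c_32^{-j/2}$ as $h\to0$. Now
$$\frac{u(0,\sqrt h\,\mathcal Ke^{0,h})+u(0,-\sqrt h\,\mathcal Ke^{0,h})-2u(0,0)}{h}=\sum_j\frac{2\big(\Phi_j(\sqrt h\,y_{j,h})-\Phi_j(0)\big)}{j\,h}.$$
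The terms are nonnegative, and the $j$-th one tends to $c_2c_3^2/j>0$. By Fatou's lemma the sum tends to infinity. Under (3.2) it would have a finite limit. ∎

**Remark 3.6.** The case $H=1/2$ shows that Lipschitz continuity in the supremum norm is not enough for a classical solution. We do not treat degenerate $\sigma$ or Isaacs equations. Also, the control and the noise act here through the same kernel. So Theorem 3.3 does not contain the results of [GM] on semilinear problems in which they act through different operators.

## 4 Examples

### 4.1 Path-dependent equations and pointwise delays

With $K=I$, Theorem 3.3 covers path-dependent HJB equations whose data satisfy Hypothesis 2.4 for some $p<2$. For a pointwise delay, consider the equation in $\mathbb R^d$
$$dx_s=\bar b(s,x_s,x_{s-T_1},y_s,a_s)\,ds+\bar\sigma(s,x_s,x_{s-T_1},y_s,a_s)\,dW_s,\qquad y_s=\int_0^sf(s-r,x_r)\,dr .$$
We start it at a time $t\ge T_1$ from a $\delta$-Hölder history. Assume that $f,\bar b,\bar\sigma$ and the running cost are bounded, continuous, and Lipschitz in all variables except $a$, uniformly in $a$. Assume also that $\bar\sigma$ is uniformly elliptic and that the final cost is Lipschitz in $(x_T,y_T)$.

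Put $X_s=(x_s,x_{s-T_1})$ and $K=(I,\,I\mathbf 1_{(T_1,\infty)})^\top$. The hypotheses hold with $p=1$ and any $H\in(\delta,1/2)$. The pointwise delay and the control may thus both appear in the diffusion coefficient.

### 4.2 Rough volatility with uncertain parameters

Take $n=d=2$ and $K(r)=\operatorname{diag}(1,r^{H-1/2})$. The first component of $X$ is a log-price and the second is a volatility factor. The matrix $\sigma(X_s,a)$ may contain an uncertain correlation and an uncertain volatility of volatility.

Assume that the coefficients are bounded, Lipschitz in the state and uniformly elliptic. Let the payoff be Lipschitz in $X_T$ and in $\int_0^TX_s\,ds$. Then the hypotheses hold with $p=1$ for every $H\in(0,1/2)$, however small. The worst-case price is a classical solution of its HJB equation.

### 4.3 Heat equations with controlled boundary noise

Let $A$ be the Dirichlet Laplacian on a smooth bounded domain $\mathcal O$, and let $D$ be the Dirichlet map. We impose the boundary datum $\sum_jf_j\dot M^j$, with $f_j\in L^2(\partial\mathcal O)$. As in [GM], the data depend on finitely many averages $\langle Y,v_i\rangle$, with $v_i\in\mathcal D((-A)^\eta)$ and $1/4<\eta<3/4$.

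For small $\varepsilon>0$, the map $D$ takes values in $\mathcal D((-A)^{1/4-\varepsilon})$, and
$$K_{ij}(r)=\big\langle(-A)^{3/4+\varepsilon-\eta}e^{rA}(-A)^{1/4-\varepsilon}Df_j,\ (-A)^\eta v_i\big\rangle .$$
Since the semigroup is analytic, Hypothesis 2.1 holds with $H=\eta-1/4-\varepsilon$. The lift of any initial state in $L^2(\mathcal O)$ is $\eta$-Hölder, so it belongs to $\mathcal X$. Theorem 3.3 applies to all coefficients and costs satisfying Hypothesis 2.4.

## 5 Verification theorem and optimal feedbacks

In this section we also allow *weak controls*. These are progressive $U$-valued processes on any filtered probability space carrying a Brownian motion. For a classical solution $v$, put
$$\mathcal G_v(s,\theta;a)=\mathcal H(s,\theta,\nabla^Kv,\nabla^{2,K}v;a)-F(s,\theta,\nabla^Kv,\nabla^{2,K}v)\ge0 .$$

### 5.1 The fundamental identity

**Proposition 5.1.** Let $v$ be a classical solution, $\theta\in\mathcal X$, and $a$ a weak control. If $t\le s_0\le s_1<s_0+\tau(s_0)$, then on $[s_0,s_1]$
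$$dv(s,\Theta_s)=\partial_tv\,ds+\nabla^Kv\cdot dM_s+\tfrac12\operatorname{tr}\big(\nabla^{2,K}v\,d\langle M\rangle_s\big), \tag{5.1}$$
with derivatives evaluated at $(s,\Theta_s)$. Moreover,
$$J(t,\theta;a)=v(t,\theta)+\mathbb E\int_t^T\mathcal G_v(s,\Theta_s;a_s)\,ds. \tag{5.2}$$

*Proof.* The function $\tau$ is bounded below on $[s_0,s_1]$. By Lemmas 2.3 and 2.5, $s\mapsto\Theta_s$ is continuous in the supremum norm, and $\sup_s\|\Theta_s\|_{\mathcal X}$ has moments of all orders. By (3.3) and (3.1), the three derivatives along $\Theta$ are continuous adapted processes with bounded moments.

Take a uniform partition $(t_j)$ of mesh $h$. Apply (3.2) at $(t_j,\Theta_{t_j})$ with $m=M_{\cdot\wedge t_{j+1}}-M_{\cdot\wedge t_j}$, and sum over $j$. The remainders add up to $O(h^\alpha)$ in $L^1(\Omega)$. The other sums converge in probability to the integrals in (5.1).

Taking expectations and using (3.1), we get
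$$\mathbb E\Big[v(s_1,\Theta_{s_1})-v(s_0,\Theta_{s_0})+\int_{s_0}^{s_1}\ell\,ds\Big]=\mathbb E\int_{s_0}^{s_1}\mathcal G_v\,ds. \tag{5.3}$$
Let $s_1\uparrow s_0+\tau(s_0)$, using (2.7) on the left and monotone convergence on the right. Summing over the finitely many intervals determined by $\mathcal T$ gives (5.2). ∎

In particular, let $K=I$, $b=\ell=0$ and $\sigma(a)=a$. Then (5.1) represents a $G$-martingale on $[0,T)$ with an explicit second order term. The same functionals $\nabla^Ku$ and $\nabla^{2,K}u$ work under every admissible law.

### 5.2 Uniqueness and optimal feedback controls

**Theorem 5.2.** Let Hypotheses 2.1 and 2.4 hold, and let $(t,\theta)\in[0,T)\times\mathcal X$.

(i) Every classical solution equals $u$.

(ii) Every weak control has cost at least $u(t,\theta)$. Equality holds if and only if, for almost every $(s,\omega)$, $a_s$ minimizes $\mathcal H(s,\Theta_s,\nabla^Ku,\nabla^{2,K}u;\cdot)$.

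(iii) Suppose that $\mathcal H(s,x,z,\Gamma;\cdot)$ has a minimizer $\mathsf a(s,x,z,\Gamma)$ depending continuously on its arguments, with the supremum norm for $x$. This holds, for example, if the minimizer is unique. Then the closed loop equation, namely (2.4) with
$$a_s=\mathsf a\big(s,\Theta_s,\nabla^Ku(s,\Theta_s),\nabla^{2,K}u(s,\Theta_s)\big), \tag{5.4}$$
has a weak solution. Every such solution is optimal.

*Proof.* (i) Identity (5.2) gives $v\le u$. For the converse, divide $[t,T]$ into $j$ equal cells. On each cell let $a^j$ be constant, equal to a Borel selection of a zero of $\mathcal G_v(r,\Theta_r;\cdot)$, where $r$ is the left endpoint. Then $a^j\in\mathcal U_t$.

Remove from $[t,T]$ the $\varepsilon$-neighbourhood of $\mathcal T$. On the remaining intervals, the right side of (5.3) tends to $0$ as $j\to\infty$, by (3.3), (2.2) and Hypothesis 2.4. On each removed interval, the left side of (5.3) is at most $C\varepsilon^H$, by (2.7) and (2.2). Hence $\limsup_jJ(t,\theta;a^j)\le v(t,\theta)+C\varepsilon^H$. Letting $\varepsilon\to0$ gives $u\le v$.

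(ii) This is (5.2) with $v=u$.

(iii) Construct $a^j$ as in (i), using the selection (5.4), and let $M^j$ be the corresponding solutions. They have uniformly bounded moments in $C^{\gamma'}$ for any $\gamma'\in(\gamma,1/2)$. Their laws are therefore tight in the separable closure of $C^{\gamma'}$ in $C^\gamma$. By Skorokhod's representation, we may assume that a subsequence converges almost surely in $C^\gamma$ to a process $M$.

By Lemma 2.3 and (3.3), for each $s\notin\mathcal T$ the values $a^j_s$ converge to the feedback (5.4) evaluated along $M$. Bounded convergence shows that $M-\int b\,ds$ is a martingale with bracket $\int\sigma\sigma^\top ds$. By Lévy's theorem, $\int\sigma^{-1}(dM-b\,ds)$ is a Brownian motion. This gives a weak solution, and optimality follows from (ii). ∎

**Remark 5.3.** We do not claim uniqueness for the closed loop equation. The Hölder exponent in (3.3) is small, and criteria for uniqueness in law such as that of [Ha] do not cover this equation.

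## Appendix A. Notation and finite dimensional results

We write $\mathbb S^d$ for the symmetric $d\times d$ matrices, $[\cdot]_\gamma$ for the Hölder seminorm, and $\|\cdot\|_k$ for the norm of $L^k(\Omega)$. Constants $C$ and $q$ may change from line to line. The cylinder $Q_h$ is $[t,t+h]\times\{|\xi|\le\sqrt h\}$.

The first result is the interior Evans–Krylov estimate for viscosity solutions, written at the point $(t,0)$.

**Theorem A.1** ([Ev, Kr]; see [Wa] for viscosity solutions). Let $G:\mathbb S^d\to\mathbb R$ be concave, with $G(0)=0$ and, for some $c,c'>0$,
$$c\operatorname{tr}\Sigma\le G(\Gamma+\Sigma)-G(\Gamma)\le c'\operatorname{tr}\Sigma\qquad\text{for all }\Gamma\in\mathbb S^d,\ \Sigma\ge0 .$$
There are $\bar\alpha\in(0,1/2)$ and $C_1$, depending only on $d,c,c'$, with the following property. If $\psi\in C(Q_h)$ is a viscosity solution of $\partial_s\psi+G(D^2\psi)=0$, then there is a polynomial
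$$P=c_*+z\cdot\xi+\tfrac12\Gamma\xi\cdot\xi-G(\Gamma)(s-t)$$
such that
$$\sup_{Q_{\kappa h}}|\psi-P|\le C_1\kappa^{1+\bar\alpha}\sup_{Q_h}|\psi|,\qquad0<\kappa\le1/4 .$$

**Theorem A.2** ([FlS, Chapter V]). Let $\sigma_0$ and $f_0$ be continuous on the compact set $U$, and let $\varphi$ be Lipschitz on $\mathbb R^d$. Then
$$\psi(s,\xi)=\inf_{a\in\mathcal U_s}\mathbb E\Big[\int_s^{t'}f_0(a_r)\,dr+\varphi\Big(\xi+\int_s^{t'}\sigma_0(a_r)\,dW_r\Big)\Big]$$
is continuous. For $s<t'$ it is a viscosity solution of
$$\partial_s\psi+\min_{a\in U}\big\{\tfrac12\operatorname{tr}(\sigma_0\sigma_0^\top(a)D^2\psi)+f_0(a)\big\}=0 .$$
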